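\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Stability of minimal surfaces under the Willmore flow]{Stability of complete minimal surfaces\\ under the Willmore flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

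\begin{abstract}
Closed local minimizers of the Willmore energy are known to be stable under the Willmore flow, and so is the plane. We prove asymptotic stability for every nondegenerate, complete embedded minimal surface of finite total curvature in $\R^3$, in particular for the catenoid and the Costa-Hoffman-Meeks surfaces. The perturbation is small in $W^{4,2}$ and need not have any symmetry. The limit is the given surface up to a rotation, whose angle we find up to a quadratic error. As applications, we show that the neck of a perturbed catenoid returns only at the rate $1/\log t$, and that stability fails in $W^{k,p}$ for every $p>2$.
\end{abstract}
\keywords{Willmore flow; Minimal surface; Finite total curvature; Asymptotic stability}
\maketitle

\section{Introduction}
Let $\Sigma\subset\R^3$ be a surface with unit normal $\nu$, second fundamental form $A$, tracefree part $A^\circ$ and mean curvature $H=\operatorname{tr}A$, so that $\Delta x=H\nu$. The Willmore flow moves $\Sigma$ with normal speed
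\begin{equation}\label{flow}
V=-\cL H,\qquad\text{where }\cL=\Delta_\Sigma+|A^\circ|^2 .
\end{equation}
Up to a factor it is the $L^2$ gradient flow of $\W(\Sigma)=\frac14\int_\Sigma H^2\,d\mu$. Its study began with Simonett \cite{Si} and with Kuwert and Sch\"atzle \cite{KS1,KS2}, who obtained convergence near round spheres. Chill, Fa\v{s}angov\'a and Sch\"atzle \cite{CFS} proved that all closed local minimizers are stable, and a free boundary version is given in \cite{DRSS}.

In this paper we are concerned with complete, noncompact surfaces. Short time existence is due to LeCrone, Shao and Simonett \cite{LSS} and to Li \cite{Li}. Stability is known for entire graphs of small slope, see Koch and Lamm \cite{KL} and Du and Yip \cite{DY}, and under the following smallness condition.

\begin{theorem}[\cite{Li}]
There is an $\ve_0>0$ such that the Willmore flow of a complete, properly immersed surface with quadratic area growth and $\int|A|^2\,d\mu\le\ve_0$ exists for all times and subconverges to a plane.
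\end{theorem}

The absolute minimizers of $\W$ are the minimal surfaces, and one expects them to attract the flow whatever their Morse index for the area. However, a nonflat complete minimal surface has $\int|A|^2\,d\mu\geq 8\pi$. To our knowledge stability has not been proved for any of them, not even for the catenoid.

Throughout, $M\subset\R^3$ is a complete, connected, nonflat embedded minimal surface of finite total curvature, with Jacobi operator $L=\Delta_M+|A|^2$. We choose coordinates such that the ends of $M$ are horizontal and the $x_3$-axis is the axis of a catenoidal end. Consider the Killing fields and Jacobi fields
\[
X=a+\theta Z,\qquad \phi_X=\la X,\nu\ra,\qquad\text{where } a\in\R^2\times\{0\},\ \theta\in\R,\ Z(x)=e_3\times x .
\]
The functions $\phi_X$ tend to zero at infinity. We call $M$ \emph{nondegenerate} if there are no other solutions of $L\phi=0$ with this property; the notion goes back to P\'erez and Ros \cite{PR}. The catenoid is nondegenerate, since its bounded Jacobi fields correspond to the first eigenfunctions of the sphere. The Costa-Hoffman-Meeks surfaces of every genus are nondegenerate, since their bounded Jacobi fields form a space of dimension four, by Nayatani \cite{Na} and Morabito \cite{Mo}. This space is spanned by $\la e_3,\nu\ra$ and the $\phi_X$.

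We write the flow as a family of normal graphs $\Sigma_t=\{x+u(x,t)\nu(x):x\in M\}$. By a solution we mean a function $u$, small in $C^2(M)$, which on bounded time intervals belongs to $C^0(W^{4,2})\cap L^2(W^{6,2})\cap W^{1,2}(W^{2,2})$ and solves \eqref{flow}.

\begin{theorem}[stability]\label{main}
Let $M$ be nondegenerate. There are constants $\ve_0>0$ and $C<\infty$, depending only on $M$, such that for $\|u_0\|_{W^{4,2}}<\ve_0$ the Willmore flow with initial value $u_0$ has a unique global solution, and
\begin{equation}\label{mainest}
\|u(t)\|_{W^{4,2}}^2+(1+t)\,\W(\Sigma_t)\le C\|u_0\|_{W^{4,2}}^2\qquad\text{for all }t\ge0 .
\end{equation}
As $t\to\infty$, the functions $u(t)$ converge in $W^{4,2}(M)$. The graph of the limit is obtained by rotating $M$ about the $x_3$-axis by an angle $\theta_\infty$.
\end{theorem}

The angle plays a role only in the \emph{rotational case}, by which we mean that $\phi_Z\in L^2(M)$ and $\phi_Z\not\equiv0$. This case includes the Costa-Hoffman-Meeks surfaces but not the catenoid.

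\begin{corollary}[limit surface]\label{cor}
In the rotational case one has
\[
\Big|\theta_\infty-\frac{\int_M u_0\,\phi_Z\,d\mu}{\int_M\phi_Z^2\,d\mu}\Big|\le C\|u_0\|^2_{W^{4,2}} .
\]
In all other cases the flow converges to $M$ itself.
\end{corollary}

\begin{remark}
The result is sharp in two respects. First, there is no algebraic rate of convergence: for the catenoid, even small compactly supported perturbations decay in general like $1/\log t$, see Theorem \ref{thmlog}. Second, $W^{4,2}$ cannot be replaced by any $W^{k,p}$ with $p>2$, even if the initial energy is arbitrarily small, see Theorem \ref{thmunstable}.
\end{remark}

\begin{remark}
Our proof needs nondegeneracy, and we do not know whether Theorem \ref{main} holds without it.
\end{remark}

The linearized flow is $\partial_tu=-L^2u$, and the essential spectrum of $L^2$ is $[0,\infty)$. So there is no spectral gap, and the \L ojasiewicz-Simon argument of \cite{CFS} is not available. Moreover, the Jacobi fields of horizontal translations decay like $1/|x|$ and just fail to be square integrable. They produce quadratic terms of size $(\log t)^{-2}$, which are far from integrable in time. We remove these terms by testing the equation with Killing fields along the moving surface. For closed surfaces, Kuwert and Scheuer \cite{KSch} used this device to bound the drift of the barycenter by the energy. Here the fields must be cut off at the radius $t^{1/4}$, and the resulting errors are controlled by a weighted $L^2$ estimate in the spirit of Alinhac's ghost weight \cite{Al}.

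Our Lyapunov functional is the integral of the distance function over the region between two surfaces, as used for closed surfaces in \cite{AFJM}. An $L^2$ approach to stability on noncompact spaces was carried out by Deruelle and Kr\"oncke \cite{DK} for the Ricci flow near ALE metrics. Logarithmically slow parameters also occur for the equivariant harmonic map flow, see Gustafson, Nakanishi and Tsai \cite{GNT}.

Section 2 collects facts about the ends of $M$ and about graphs over $M$. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 3. The last section contains the logarithmic law and the instability result.

\section{Preliminary estimates}
We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_U$ for the $L^2$ norm on a set $U$, and $\|\cdot\|_k$ for the $W^{k,2}$ norm. Constants depend only on $M$. With $\rho=(1+|x|^2)^{1/2}$ we put
\[
B_r=\{\rho\le r\},\qquad \Omega_r=\{r\le\rho\le2r\},\qquad\tilde\Omega_r=\{r/4\le\rho\le8r\},
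\]
as subsets of $M$. We let $\chi_r=\chi(\rho/r)$, where $0\le\chi\le1$ is smooth, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

By Osserman \cite{Os}, $M$ is conformal to a closed surface $\bar M$ with finitely many punctures $p_i$, and the Gau{\ss} map extends holomorphically to $\bar M$. By Schoen \cite{Sc}, each end is a graph
\[
x_3=\alpha_i\log|y|+\beta_i+\frac{\la\gamma_i,y\ra}{|y|^2}+O(|y|^{-2}),\qquad y=(x_1,x_2),
\]
and the expansion may be differentiated. Thus $|\nabla^jA|\le C\rho^{-2-j}$, the area of $B_r$ is at most $Cr^2$, and $\rho^{-4}d\mu$ is comparable to the area measure of $\bar M$. Not all $\alpha_i$ vanish, for otherwise $x_3$ would be a bounded harmonic function. Our choice of coordinates means that $\alpha_1\ne0$ and $\gamma_1=0$. Distinct ends have positive distance \cite{LR}, hence $M$ has a tubular neighborhood of fixed width. For $\vp$ supported in $B_{2r}$, the Michael-Simon inequality \cite{MS} gives
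\begin{equation}\label{sob}
\|\vp\|+r^{1/2}\|\vp\|_{L^4}\le Cr\|\nabla\vp\| .
\end{equation}

Let $\fg$ be the space of the fields $X=a+\theta Z$, with a fixed norm. For the catenoid we omit $Z$, so that $X\mapsto\phi_X$ is always injective. On the $i$-th end
\begin{equation}\label{tail}
\phi_X=\pm\frac{\la\alpha_ia-\theta\gamma_i^\perp,y\ra}{|y|^2}+O(|X|\,|y|^{-2}),
\end{equation}
where $\perp$ is the rotation by $\pi/2$. In the rotational case all $\gamma_i$ vanish, and we put $I(X)=|\int_M\phi_X\phi_Z\,d\mu|$. In the other cases we put $I(X)=0$. From \eqref{tail} we obtain an $r_0\geq4$ such that
\begin{equation}\label{coerc}
|X|\le C\big(\|\phi_X\|_{\Omega_r}+I(X)\big)\qquad\text{for all }r\ge r_0 .
\end{equation}

\medskip
{\em Graphs:} Let $\Sigma$ be the graph of a function $u\in W^{4,2}(M)$ with $\|u\|_{C^2}\le\ve_1$, where $\ve_1$ is small. We identify functions on $\Sigma$ and on $M$; the two metrics are uniformly equivalent. From now on $\nu$, $A$ and the Gau{\ss} curvature $K$ refer to $M$, while $H$, $V$ and $\cL$ refer to $\Sigma$. We put $h^2=\int_\Sigma H^2\,d\mu$ and
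\[
[u]=|\nabla^2u|+\rho^{-1}|\nabla u|+\rho^{-2}|u|,\qquad q(u)=|u||\nabla^2u|+|\nabla u|^2+\rho^{-4}u^2 .
\]
With $P=(1-uA)^{-1}\nabla u$ and $\kappa=(1+|P|^2)^{-1/2}$ one computes
\begin{gather*}
g_\Sigma=(1-uA)^2+du\otimes du,\qquad\nu_\Sigma=\kappa(\nu-P),\\
A_\Sigma=\kappa\big(A-uA^2+\nabla^2u+du\otimes AP+AP\otimes du+u\nabla_PA\big).
\end{gather*}
Expanding these formulae, we get for any function $\vp$
\begin{align}
|H-Lu|&\le C\big((\rho^{-2}|u|+|\nabla u|^2)|\nabla^2u|+\rho^{-2}|\nabla u|^2+\rho^{-4}u^2\big),\label{expH}\\
|(\cL-L)\vp|&\le C(\rho^{-2}|u|+|\nabla u|^2)|\nabla^2\vp|+C(\rho^{-2}+|\nabla^2u|)[u]\,|\vp|\label{expL}\\
&\quad+C(\rho^{-2}|\nabla u|+\rho^{-3}|u|+|\nabla u||\nabla^2u|)|\nabla\vp| .\notag
\end{align}
The first and last terms on the right of \eqref{expL} also bound $(\Delta_\Sigma-\Delta_M)\vp$. In particular
\begin{gather}
|H-Lu|+|H-\cL u|\le Cq(u),\label{expq}\\
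|[\Delta_\Sigma,\chi_r]\vp|\le C\big(r^{-1}|\nabla\vp|+(r^{-2}+r^{-1}|\nabla^2u|)|\vp|\big),\label{comm}
\end{gather}
where the commutator is supported in $\Omega_r$. We also note that
\begin{equation}\label{normal}
|\nu_\Sigma-\nu|\le C|\nabla u|,\qquad|\nabla(\nu_\Sigma-\nu)|\le C(|\nabla^2u|+\rho^{-2}|\nabla u|).
\end{equation}
Along the flow we have $V=\kappa\,\partial_tu$, and therefore
\begin{equation}\label{basic}
\partial_tz\,d\mu_M=V\,d\mu_\Sigma\quad\text{for }z=u+\tfrac13Ku^3,\qquad\qquad\frac{d}{dt}h^2=-2\int_\Sigma V^2\,d\mu .
\end{equation}

For $R\ge1$ we introduce a weight and a weighted norm by
\[
\omega=\frac{\rho^4}{\rho^4+R^4},\qquad m^2=\int_M\omega(1-\omega)u^2\,d\mu=R^4\|\omega\rho^{-2}u\|^2 .
\]

\begin{lemma}\label{leminterior}
If $\|u\|_{C^2}\le\ve\le\ve_1$, then for all $r,R\ge1$
\begin{align}
\|[u]\|_{\Omega_r}+\ve^{-1}\|q(u)\|_{\Omega_r}&\le C\big(\|H\|_{\tilde\Omega_r}+r^{-2}\|u\|_{\tilde\Omega_r}\big),\label{int1}\\
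\|\omega[u]\|+\ve^{-1}\|\omega q(u)\|&\le C(h+R^{-2}m).\label{int2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{expH} we have $|\Delta_M u|\le|H|+C\ve_1|\nabla^2u|+C\rho^{-2}|\nabla u|+C\rho^{-4}|u|$. The sets $r^{-1}\tilde\Omega_r$ have uniformly bounded geometry. So the interior $W^{2,2}$ estimate bounds $\|[u]\|_{\{r/2\le\rho\le4r\}}$ by the right hand side of \eqref{int1}. For $q(u)$ we apply $\|\nabla \vp\|_{L^4}^2\le C\|\vp\|_{L^\infty}\|\nabla^2\vp\|$ to a cutoff of $u$. Since $\sup\omega\le C\inf\omega$ on each $\tilde\Omega_r$, summing over dyadic $r$ gives \eqref{int2}.
\end{proof}

{\em Short time existence:} We need a version in Sobolev spaces. Put $\tn{u}=\|u\|_{L^\infty}+\|\nabla u\|_3$.

\begin{lemma}\label{lemshort}
The following holds for sufficiently small $\ve_2>0$.

{\rm(a)} If $u_0\in W^{4,2}$ and $\tn{u_0}\le\ve_2$, there is a unique solution on some interval $[0,T]$. For $\|u_0\|_4\le\ve_2$ one can take $T=1$.

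{\rm(b)} If $u$ is a solution with $\|u(t)\|_4\le\ve_2$ on $[0,T]$, and $w$ is a stationary solution with $\|w\|_6\le\ve_2$, then for $t\le T$
\[
\|u(t)-w\|_4^2\le Ce^{-t/C}\|u_0-w\|_4^2+C\int_0^te^{-(t-s)/C}\|u(s)-w\|^2\,ds .
\]
\end{lemma}

\begin{proof}
The equation reads $\partial_tu+L^2u=N(u)$, where
\[
N(u)=b_1*\nabla^4u+b_2*\nabla^3u*\nabla^3u+b_3*\nabla^3u+b_4 .
\]
The $b_i$ are uniformly smooth functions of $(x,u,\nabla u,\nabla^2u)$. At $u=0$ the coefficients $b_1$ and $b_3$ vanish, and $b_4$ vanishes to second order. As $W^{2,2}(M)$ is an algebra, interpolation yields $\|N(u)\|_2\le C\tn{u}\,\|u\|_6$ and
\[
\|N(u)-N(w)\|_2\le C(\tn{u}+\tn{w})\|u-w\|_6+C(\|u\|_6+\|w\|_6)\|u-w\|_4
\]
for small $\tn{u}$ and $\tn{w}$. For large $c$ the operator $B=c-L$ is selfadjoint, and $\|B^j\vp\|$ is equivalent to $\|\vp\|_{2j}$. By the spectral theorem, the linear problem with data in $W^{4,2}$ and right hand side in $L^2(W^{2,2})$ is boundedly solvable in our class, uniformly for $T\le1$. Now (a) follows from the contraction principle in a small ball around $e^{-tL^2}u_0$. Here $T$ is chosen such that $e^{-tL^2}u_0$ is small in $L^2(W^{6,2})$ and close to $u_0$ in $C^0(W^{4,2})$.

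In (b) we have $\|N(u)-N(w)\|_2\le C\ve_2\|\vp\|_6$ for $\vp=u-w$. Applying $B^2$ and testing with $B^2\vp$ gives $\frac{d}{dt}\|B^2\vp\|^2+\frac12\|B^3\vp\|^2\le C\|\vp\|^2$, and the claim follows.
\end{proof}

{\em Rigid motions:} Let $d$ be the signed distance from $M$. Extending $\phi_X$ constantly along the normals, we have $\phi_X=\la X,Dd\ra$ and $|D^j\phi_X|\le C|X|\rho^{-1-j}$ near $M$. For small $X\in\fg$ let $e^X$ be the time one map of $X$, and put $M_X=e^XM$ and $d_X=d\circ e^{-X}$. Then
\[
d-d_X=\int_0^1\phi_X\circ e^{-sX}\,ds,\qquad\la X,Dd_X\ra=\phi_X\circ e^{-X}.
\]
Using $|X(x)|\le C|X|\rho$, we conclude that
\begin{align}
|D^j(d-d_X)|&\le C|X|\rho^{-1-j}&&(j\le2),\label{d1}\\
|D^j(d-d_X-\phi_X)|+|D^j(d-d_X-\la X,Dd_X\ra)|&\le C|X|^2\rho^{-1-j}&&(j\le1).\label{d2}
\end{align}
In the rotational case $|D^j\phi_Z|\le C\rho^{-2-j}$, and hence for $j\le2$
\begin{equation}\label{d3}
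|D^j(d-d_{\theta Z})|\le C|\theta|\rho^{-2-j},\qquad|D^j(\phi_Z-\phi_Z\circ e^{-X})|\le C|X|\rho^{-2-j}.
\end{equation}

If $\|u\|_{C^2}+|X|\le\ve$ is small, then $\Sigma$ is also the graph of a function $v$ over $M_X$, with $\|v\|_{C^2}\le C\ve$. As functions on $\Sigma$ we have $u=d$ and $v=d_X$. We identify $M_X$ with $M$ by $e^X$, so that all the estimates above apply to $v$. The two values of $\rho$ which are thus assigned to a point of $\Sigma$ differ by less than one.

\section{Proof of Theorem \ref{main}}
The proof rests on the following local form of the invariance of $\W$ under rigid motions. For closed surfaces and $\chi=1$ it is a case of the identity used in \cite{KSch}. Integrals containing $H$ or $V$ are taken over $\Sigma$.

\begin{lemma}\label{lemkilling}
Let $Y$ be a Killing field, $\psi=\la Y,\nu_\Sigma\ra$, and let $\chi$ be a cutoff function with compact support. Then
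\begin{equation}\label{noether}
\int V\chi\psi=-\int H[\Delta_\Sigma,\chi]\psi-\frac12\int H^2\la Y,\nabla\chi\ra .
\end{equation}
If $\vp\in W^{2,2}(\Sigma)$ is decomposed as $\vp=\vp_1+\psi+E$, then
\begin{equation}\label{split}
\int V\vp=\int V\chi E+\int H[\Delta_\Sigma,\chi]E-\int H\big(\chi\cL\vp_1+(1-\chi)\cL\vp\big)-\frac12\int H^2\la Y,\nabla\chi\ra .
\end{equation}
\end{lemma}

\begin{proof}
Rigid motions preserve $H$, so $\Delta_\Sigma\psi+|A_\Sigma|^2\psi=-\la Y,\nabla H\ra$. Further $\operatorname{div}Y^\top=H\psi$ and $|A^\circ_\Sigma|^2=|A_\Sigma|^2-\frac12H^2$. It follows that
\[
H\cL\psi=-\tfrac12\operatorname{div}(H^2Y^\top),\qquad\text{hence}\qquad\int\chi H\cL\psi=\frac12\int H^2\la Y,\nabla\chi\ra .
\]
Now we apply $\int V\xi=-\int H\cL\xi$ to $\xi=\chi\psi$ and to $\xi=\vp-\chi E$.
\end{proof}

Next we need a spectral gap on large balls which is free of logarithmic losses. We put
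\[
|\vp|_*=\|\rho^{-2}\vp\|+\|\nabla\vp\|,\qquad\|\vp\|_*=|\vp|_*+\|\rho\nabla^2\vp\| .
\]
The first norm is equivalent to that of $W^{1,2}(\bar M)$, so $\|\rho^{-1}\vp\|_{L^4}\le C|\vp|_*$. The Sobolev embeddings on $M$ then give $\|\nabla\vp\|_{L^4}+\|\rho^{-1}\vp\|_{L^\infty}\le C\|\vp\|_*$, and therefore
\begin{equation}\label{qstar}
\|q(\vp)\|\le C\|\vp\|_*^2 .
\end{equation}

\begin{lemma}\label{lemlinear}
Let $M$ be nondegenerate and $r\geq r_0$. If $\vp\in W^{2,2}(M)$ is supported in $B_{2r}$ and satisfies
\begin{equation}\label{orth}
\int_M\chi_{r_0}\vp\,\phi_Y\,d\mu=0\qquad\text{for all }Y\in\fg,
\end{equation}
then $\|\vp\|_*\le Cr\|L\vp\|$.
\end{lemma}

\begin{proof}
Put $\ell=r\|L\vp\|$. As observed by Fischer-Colbrie \cite{FC}, the form $Q(\vp)=\int_M(|\nabla\vp|^2-|A|^2\vp^2)\,d\mu$ belongs to a Schr\"odinger operator with smooth potential on $\bar M$. We write $\vp=\vp_-+b+\vp_+$ according to its negative, zero and positive eigenspaces. The functions $\vp_-$ and $b$ lie in fixed finite dimensional subspaces of $C^\infty(\bar M)$. Thus
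\[
c|\vp_-|_*^2\le-Q(\vp_-)=\int_M\vp_-L\vp\,d\mu\le C\ell\,|\vp_-|_*,
\]
which gives $|\vp_-|_*\le C\ell$. By \eqref{sob} we obtain
\begin{equation}\label{plus}
c|\vp_+|_*^2\le Q(\vp)-Q(\vp_-)\le C\ell\,|\vp|_*+C\ell^2 .
\end{equation}
To estimate $b$, consider $f=L(b\log\rho)=b\Delta\log\rho+2\la\nabla b,\nabla\log\rho\ra$. We have $\Delta\log\rho=2\rho^{-4}(1+\la x,\nu\ra^2)$ and $|\nabla b|\le C|b|_*\rho^{-2}$, so $|f|\le C|b|_*\rho^{-3}$. Since $Lb=0$ and $\|\log(\rho/r)\|_{B_{2r}}\le Cr$, we get
\[
\Big|\int_Mf\vp\,d\mu\Big|=\Big|\int_Mb\log(\rho/r)\,L\vp\,d\mu\Big|\le C|b|_*\ell .
\]
On the other hand $|\int_Mf\vp_\pm\,d\mu|\le C|b|_*|\vp_\pm|_*$, and
\[
\int_Mfb\,d\mu=\int_M\operatorname{div}(b^2\nabla\log\rho)\,d\mu=2\pi\sum_ib(p_i)^2 .
\]
Together with \eqref{orth} this shows, for a basis $Y_j$ of $\fg$,
\[
\sum_ib(p_i)^2+\sum_j\Big(\int_M\chi_{r_0}b\,\phi_{Y_j}\,d\mu\Big)^2\le C|b|_*(\ell+|\vp_+|_*)+C(\ell+|\vp_+|_*)^2 .
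\]
By nondegeneracy the left hand side is a positive definite form in $b$. Hence $|b|_*\le C(\ell+|\vp_+|_*)$, and \eqref{plus} yields $|\vp|_*\le C\ell$. Finally, Bochner's formula gives $\|\rho\nabla^2\vp\|\le C(\|\rho\Delta\vp\|+\|\nabla\vp\|)\le C\ell$.
\end{proof}

In the next two propositions the time is fixed. We assume that $M$ is nondegenerate and that
\begin{equation}\label{hyp}
\|u\|+\|u\|_{C^2}+R^2h\le\ve,\qquad\text{and}\quad\int_Mz\,\phi_Z\,d\mu=0\ \text{ in the rotational case}.
\end{equation}
The errors are measured by
\[
\delta=R^2h+m+\ve/R\le C\ve .
\]

\begin{proposition}\label{propdec}
There is an $R_0$ such that for small $\ve$ and $R\ge R_0$, \eqref{hyp} implies the following. For some $X\in\fg$, the surface $\Sigma$ is the graph of a function $v$ over $M_X$ with
\begin{gather}
|X|+R\|\chi_Rv\|_*+R^2\|[v]\|_{\Omega_R}+\ve^{-1}R^2\|\chi_Rq(v)\|\le C\delta,\label{dec1}\\
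|X|^2\log R\le C\ve^2 .\label{dec2}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{d2}, the graph function over $M_X$ is $u-\phi_X+O(\ve|X|+|X|^2)$ on $B_{2r_0}$. By Brouwer's theorem there is an $X$ with $|X|\le C\ve$ for which this function $v$ satisfies \eqref{orth}.

Put $\lambda(r)=r\|\chi_rv\|_*$ for $2r_0\le r\le R$. We have $|L(\chi_rv)|\le|H|+C\chi_rq(v)+|[\Delta_M,\chi_r]v|$, and $q(v)=q(\chi_rv)$ on $B_r$. Therefore Lemma \ref{lemlinear}, \eqref{qstar} and \eqref{int1} give
\[
\lambda(r)\le C\big(r^2h+\|v\|_{\tilde\Omega_r}\big)+C\lambda(r)^2 .
\]
By \eqref{d1} the bracket is at most $C\ve$, and for $r=R$ it is at most $C(\delta+|X|)$. As $\lambda$ is continuous and $\lambda(2r_0)\le C\ve$, it follows that $\lambda(r)\le C\ve$ for all $r\le R$. So the quadratic term can be absorbed, and $\lambda=\lambda(R)$ satisfies
\begin{equation}\label{lam}
\lambda\le C(\delta+|X|).
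\end{equation}

It remains to bound $X$. By \eqref{d2} we have $\phi_X=u-v+O(|X|^2\rho^{-1})$. H\"older's inequality, \eqref{sob} and the bound for $\|\rho^{-1}\chi_Rv\|_{L^4}$ give
\begin{equation}\label{vsmall}
\|v\|_{B_r}\le C(r/R)^{1/2}\lambda\quad\text{for }r\le R,\qquad\int_{B_R}\rho^{-2}|v|\,d\mu\le CR^{-1/2}\lambda .
\end{equation}
In the rotational case \eqref{hyp} implies $|\int u\phi_Z|\le C\ve^2\int\rho^{-6}|u|$. The integral of $\rho^{-2}(|u|+|\phi_X|)$ over $M\setminus B_{R/2}$ is at most $C\ve/R$. Splitting the integrals at $\rho=R/2$, we find
\begin{equation}\label{IX}
I(X)\le C\big(R^{-1/2}\lambda+\ve/R+\ve|X|\big).
\end{equation}
We now use \eqref{coerc} with $r=\sigma R$, where $\sigma$ is small. Since $\|u\|_{\Omega_{\sigma R}}\le C\sigma^{-2}m$, we obtain from \eqref{lam}, \eqref{vsmall} and \eqref{IX}
\[
|X|\le C\sigma^{-2}\delta+C\big(\sigma^{1/2}+R^{-1/2}+\ve\big)(\delta+|X|).
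\]
We first choose $\sigma$, then $R_0\geq r_0/\sigma+100r_0^2$ large, and then $\ve$ small. This gives $|X|+\lambda\le C\delta$. The other terms in \eqref{dec1} are estimated by \eqref{int1} and \eqref{qstar}.

For \eqref{dec2} we square \eqref{coerc} and sum over dyadic $r\in[r_0,R/4]$. The result is
\[
|X|^2\log R\le C\big(\|\phi_X\|_{B_{R/2}}^2+I(X)^2\log R\big)\le C\ve^2+C\ve^2|X|^2\log R ,
\]
and the last term can be absorbed.
\end{proof}

\begin{proposition}\label{propkey}
Under the assumptions of Proposition \ref{propdec} we have
\begin{equation}\label{key1}
\Big|\int Vu+h^2\Big|\le C\ve\,\delta\,\big(\|V\|+R^{-2}h\big).
\end{equation}
In the rotational case we have in addition
\begin{equation}\label{key2}
\Big|\int V\phi_Z\Big|\le C\,\delta\,\big(\|V\|+R^{-2}h\big).
\end{equation}
\end{proposition}

\begin{proof}
We apply \eqref{split}, where $\chi$ is the cutoff function $\chi_R$ of the base $M_X$. For \eqref{key1} we take $\vp=u$, $\vp_1=v$ and $Y=X$. Then
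\[
E=\big(d-d_X-\la X,Dd_X\ra\big)+\la X,Dd_X-\nu_\Sigma\ra .
\]
By \eqref{d2}, and by \eqref{normal} applied to $v$,
\[
|E|\le C|X|\big(|X|\rho^{-1}+\rho|\nabla v|\big),\qquad|\nabla E|\le C|X|\big(|X|\rho^{-2}+|\nabla v|+\rho|\nabla^2v|\big).
\]
Proposition \ref{propdec} and \eqref{comm} now yield
\begin{align*}
\|\chi E\|&\le C|X|\big(|X|(\log R)^{1/2}+R\|\nabla v\|_{B_{2R}}\big)\le C\ve\delta,\\
\|[\Delta_\Sigma,\chi]E\|&\le C|X|\big(|X|R^{-2}+\|[v]\|_{\Omega_R}\big)\le C\ve\delta R^{-2}.
\end{align*}
By \eqref{expq}, \eqref{int2} and \eqref{dec1},
\[
\|\chi\cL v+(1-\chi)\cL u-H\|\le C\|\chi q(v)\|+C\|\omega q(u)\|\le C\ve\delta R^{-2}.
\]
The last term in \eqref{split} is at most $C|X|h^2\le C\ve\delta R^{-2}h$. This proves \eqref{key1}.

For \eqref{key2} we take $\vp=\phi_Z$, $\vp_1=0$ and $Y=(e^X)_*Z$, which generates the rotations about the axis of $M_X$. Then $\la Y,Dd_X\ra=\phi_Z\circ e^{-X}$, so that
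\[
E=(\phi_Z-\phi_Z\circ e^{-X})+\la Y,Dd_X-\nu_\Sigma\ra .
\]
By \eqref{d3} and \eqref{normal} we have $|E|\le C(|X|\rho^{-2}+\rho|\nabla v|)$ and $|\nabla E|\le C(|X|\rho^{-3}+|\nabla v|+\rho|\nabla^2v|)$. As before, $\|\chi E\|\le C\delta$ and $\|[\Delta_\Sigma,\chi]E\|\le C\delta R^{-2}$. Since $L\phi_Z=0$, \eqref{expL} gives $|\cL\phi_Z|\le C[u]$, and thus $\|(1-\chi)\cL\phi_Z\|\le C\delta R^{-2}$ by \eqref{int2}. The last term in \eqref{split} is at most $Ch^2\le C\delta R^{-2}h$.
\end{proof}

To integrate these inequalities in time we need a bound for $m$.

\begin{lemma}\label{lemweight}
Let $u$ be a solution with $\|u\|_{C^2}\le\ve_1$, and let $R^4=t_0+t$ for some $t_0\ge1$. Then $\cJ=\int_M\omega\,(\frac12u^2+\frac14Ku^4)\,d\mu$ satisfies
\[
\frac{d\cJ}{dt}+\frac{m^2}{8R^4}\le Ch^2 .
\]
\end{lemma}

\begin{proof}
We have $\partial_t\omega=-\omega(1-\omega)R^{-4}$, and $|\nabla^j\omega|\le C\omega\rho^{-j}$ for $j\le2$. By \eqref{expL} it follows that $|\cL(\omega u)|\le C\omega[u]$. Now \eqref{basic} and \eqref{int2} give
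\[
\frac{d\cJ}{dt}\le-\frac{m^2}{4R^4}-\int H\cL(\omega u)\le-\frac{m^2}{4R^4}+Ch\,(h+R^{-2}m).\qedhere
\]
\end{proof}

We come to the proof of Theorem \ref{main}. Let $\ve=\Lambda\|u_0\|_4$, where the constant $\Lambda\ge1$ is fixed below and $\ve$ is small. Suppose that the solution exists on $[0,T]$ and satisfies
\begin{equation}\label{boot}
\sup_{t\le T}\|u(t)\|_4\le\ve,\qquad\int_0^Th^2\,dt\le\ve^2 .
\end{equation}
We put $R^4=R_0^4+t$. Integrating $\frac{d}{dt}(R^4h^2)=h^2-2R^4\|V\|^2$, and also Lemma \ref{lemweight}, we obtain
\begin{equation}\label{apriori}
\sup_{t\le T}R^4h^2+\int_0^T\Big(R^4\|V\|^2+\frac{m^2}{R^4}\Big)dt\le C\ve^2 .
\end{equation}

{\em Choice of the angle:} For two graphs $\Sigma'$, $\Sigma''$ with graph functions $u'$, $u''$, denote by
\[
\int_{\Sigma'}^{\Sigma''}F=\int_M\int_{u'}^{u''}F(x+s\nu)(1+Ks^2)\,ds\,d\mu
\]
the signed volume integral over the region between them. In the rotational case we consider
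\[
\cD(t,\theta)=\int_{M_{\theta Z}}^{\Sigma_t}d_{\theta Z},\qquad\cP(t,\theta)=\int_{M_{\theta Z}}^{\Sigma_t}\la Z,Dd_{\theta Z}\ra\qquad\text{for }|\theta|\le C\ve .
\]
By \eqref{d3} and $u\in C^1(L^2)$, both are finite and of class $C^1$. Since $\partial_\theta d_{\theta Z}=-\la Z,Dd_{\theta Z}\ra$, we have
\[
\partial_\theta\cD=-\cP,\qquad\partial_\theta\cP=-\|\phi_Z\|^2+O(\ve).
\]
So the equation $\cP(t,\theta(t))=0$ defines a $C^1$ function with $|\theta(t)|\le C\|u(t)\|$. In the other cases we put $\theta(t)=0$ and define $\cD(t,0)$ by the same formula.

Let $\tilde u$ be the graph function of $\Sigma_t$ over $M_{\theta(t)Z}$. Then $\cD(t)=\cD(t,\theta(t))$ is comparable to $\|\tilde u\|^2$, and
\begin{equation}\label{ode}
\cD'=\int V\tilde u,\qquad|\theta'|\le C\Big|\int V\la Z,Dd_{\theta Z}\ra\Big| .
\end{equation}
The equation $\cP=0$ is the orthogonality condition in \eqref{hyp} for the rotated base. By \eqref{d3} and \eqref{apriori}, the function $\tilde u$ satisfies \eqref{hyp} with $C\ve$ in place of $\ve$. From now on $\delta$ refers to $\tilde u$. As $|\tilde u-u|\le C\ve\rho^{-2}$ and $\int_M\omega\rho^{-4}\,d\mu\le CR^{-2}$, we have $\delta\le C(R^2h+m+\ve/R)$. Therefore \eqref{boot}, \eqref{apriori} and the Cauchy-Schwarz inequality give
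\begin{equation}\label{deltaint}
\int_0^T\frac{\delta^2}{R^4}\,dt\le C\ve^2,\qquad\int_0^T\delta\,\big(\|V\|+R^{-2}h\big)\,dt\le C\ve^2 .
\end{equation}

{\em Global existence:} Combining Proposition \ref{propkey}, \eqref{ode} and \eqref{deltaint}, we obtain for $t\le T$
\begin{equation}\label{close}
\cD(t)+\int_0^th^2\,ds\le C\|u_0\|^2+C\ve^3,\qquad\int_0^t|\theta'|\,ds\le C\ve^2 .
\end{equation}
Hence $\|u(t)\|\le C(\cD(t)^{1/2}+|\theta(t)|)\le C(\|u_0\|+\ve^{3/2})$. Lemma \ref{lemshort}(b) with $w=0$ then shows
\[
\sup_{t\le T}\|u(t)\|_4+\Big(\int_0^Th^2\,dt\Big)^{1/2}\le C_1\big(\|u_0\|_4+\ve^{3/2}\big),
\]
where $C_1\geq1$ is independent of $\Lambda$ and $T$. For $\Lambda=4C_1$ and small $\ve_0$, the right hand side is at most $\ve/2$. By Lemma \ref{lemshort}(a) and continuity, the solution is global and \eqref{boot} holds for all $T$. With \eqref{apriori} this proves \eqref{mainest}.

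{\em Convergence:} By \eqref{close} the limit $\theta_\infty=\lim\theta(t)$ exists. Also $\cD'$ is integrable by \eqref{key1}, so $\cD(t)$ converges. We show that its limit is zero.

Fix $t_1>0$ and apply Lemma \ref{lemweight} on $[t_1,T]$ with $t_0=T$. This gives
\[
\int_M\frac{\rho^4u(T)^2}{\rho^4+2T}\,d\mu\le C\int_M\frac{\rho^4u(t_1)^2}{\rho^4+T}\,d\mu+C\int_{t_1}^\infty h^2\,dt .
\]
Letting first $T\to\infty$ and then $t_1\to\infty$, we see that $\int_M\omega u^2\,d\mu\to0$ along the flow. Further $R^4h^2\to0$, because $h^2$ is monotone and integrable. In particular
\begin{equation}\label{deltazero}
\delta(t)\to0\qquad\text{as }t\to\infty .
\end{equation}
By \eqref{d1} and Proposition \ref{propdec} we have $\|\tilde u\|_{B_{R/2}}\le C\delta(\log R)^{1/2}$, and thus
\[
\cD\le C\int_M\omega u^2\,d\mu+C\ve^2R^{-2}+C\delta^2\log R .
\]
Since $\int^\infty dt/(t\log t)$ diverges, \eqref{deltaint} forces $\liminf\delta^2\log R=0$. Hence $\cD(t)\to0$.

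It follows that $u(t)\to w$ in $L^2$, where $w$ is the graph function of $M_{\theta_\infty Z}$. This is a stationary solution with $\|w\|_6\le C\ve$. Lemma \ref{lemshort}(b) gives convergence in $W^{4,2}$, and Theorem \ref{main} is proved.

{\em The limit angle:} Outside the rotational case $\theta_\infty=0$ by definition. In the rotational case $\cP(0,0)=\int_Mu_0\phi_Z\,d\mu+O(\ve^3)$, and the formula for $\partial_\theta\cP$ yields
\[
\theta(0)=\|\phi_Z\|^{-2}\int_Mu_0\phi_Z\,d\mu+O(\ve^2).
\]
By \eqref{close} we have $|\theta_\infty-\theta(0)|\le C\ve^2$. This proves Corollary \ref{cor}.

\section{Applications}
Both results of this section come from the conservation law for a horizontal unit vector $e$. Let $\phi=\la e,\nu\ra$ and $\psi=\la e,\nu_\Sigma\ra$. By \eqref{expL}, \eqref{comm} and \eqref{normal} we have $[\Delta_\Sigma,\chi_r]\psi=[\Delta_M,\chi_r]\phi+O(r^{-1}[u])$ on $\Omega_r$. For any solution with $\|u\|_{C^2}\le\ve_1$, we therefore get from \eqref{basic}, \eqref{noether} and \eqref{int1}
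\begin{equation}\label{law}
\frac{d}{dt}\int_M\chi_r\phi z\,d\mu=-\int H[\Delta_M,\chi_r]\phi+\int V\chi_r(\phi-\psi)+O\big(r^{-1}h(h+r^{-2}\|u\|)\big).
\end{equation}
Here $\|\phi-\psi\|\le C\|\nabla u\|$ and $\|[\Delta_M,\chi_r]\phi\|\le Cr^{-2}$.

\begin{theorem}[logarithmic law]\label{thmlog}
Let $M$ be the catenoid $|y|=\cosh x_3$. Let $u$ be as in Theorem \ref{main}, and assume $\rho^{-1}u_0\in L^1(M)$. Then there is a horizontal vector $p$ such that
\[
(\log t)\,u(\cdot,t)\to\frac2\pi\la p,\nu\ra\qquad\text{locally uniformly as }t\to\infty .
\]
Its components satisfy $|p_j-\int_Mu_0\la e_j,\nu\ra\,d\mu|\le C\|u_0\|_{W^{4,2}}^2$ for $j=1,2$.
\end{theorem}

In particular $p\ne0$ for all small nonzero multiples of a function $\vp\in C_c^\infty(M)$ with $\int_M\vp\la e_1,\nu\ra\,d\mu\ne0$.

\begin{proof}
We keep the notation of Section 3. Here $\tilde u=u$, and $X=a(t)$ is a translation. On $B_{R/2}$ we have $\|\nabla u\|_{B_{R/2}}\le C\delta$ by \eqref{d1} and \eqref{dec1}. For the remaining part, \eqref{int2} gives
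\[
\|\nabla((1-\chi_{R/4})u)\|^2\le\|u\|\,\|\Delta_M((1-\chi_{R/4})u)\|\le C\ve\delta R^{-2}\le C\delta^2 .
\]
Hence $\int_0^\infty\|V\|\|\nabla u\|\,dt\le C\ve^2$ by \eqref{deltaint}.

We integrate \eqref{law} over $[0,T]$ with the fixed radius $r=R(T)/4$, and let $T\to\infty$. As $h\in L^2(0,\infty)$, we have $T^{-1/2}\int_0^Th\,dt\to0$. So the first and third terms on the right tend to zero, and dominated convergence applies to the second. We obtain
\[
\int_M\chi_r\phi\,z(T)\,d\mu\ \to\ \la p,e\ra:=\int_M\phi\,z(0)\,d\mu+\int_0^\infty\!\!\int V(\phi-\psi)\,dt .
\]
This vector $p$ satisfies the stated estimate.

At time $T$ we insert $u=\la a,\nu\ra+v+O(|a|^2\rho^{-1})$. By \eqref{sob}, \eqref{dec1} and \eqref{deltazero},
\[
\int_{B_R}\rho^{-1}|v|\,d\mu\le CR^{1/2}\|\chi_Rv\|_{L^4}\le C\delta\to0 .
\]
The contribution of $z-u$ also tends to zero, since $\|u(T)\|\to0$. In the parametrization $(\cosh s\cos\vartheta,\cosh s\sin\vartheta,s)$ we have $\la e_1,\nu\ra^2d\mu=\cos^2\vartheta\,ds\,d\vartheta$. Thus $\int_M\chi_r\phi\la a,\nu\ra\,d\mu=2\pi\la a,e\ra\log R+O(|a|)$. Since $a\to0$, it follows that $2\pi a\log R\to p$, that is $a(t)\log t\to2p/\pi$. Finally $|v|\le C\rho\,\delta/R$ on $B_R$, and the claim follows.
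\end{proof}

We finally show that the exponent $2$ in Theorem \ref{main} is the largest possible. Nondegeneracy is not needed for this.

\begin{theorem}[instability]\label{thmunstable}
For every $M$ there exist $\eta>0$ and a sequence $u_j\in C_c^\infty(M)$ with
\[
\|u_j\|_{W^{k,p}}+\|\nabla u_j\|_{W^{k,2}}\to0\qquad\text{for all }k\ge0\text{ and }2<p\le\infty,
\]
such that no $u_j$ is the initial value of a global solution with $\sup_t\|u(t)\|_{C^2}\le\eta$.
\end{theorem}

For large $j$ these data have local solutions by Lemma \ref{lemshort}(a), and their Willmore energy tends to zero.

\begin{proof}
Fix $U_0(y)=\zeta(|y|)y_1$, where $0\le\zeta\in C_c^\infty(0,\infty)$ is not identically zero. Put
\[
\Phi=\frac{y_1}{|y|^2},\qquad U(\tau)=e^{-\tau\Delta^2}U_0,\qquad F(\tau)=\int_{\R^2}\Phi\,U(\tau)\,dy .
\]
Then $F(0)>0$. Moreover $F(\tau)\to0$ as $\tau\to\infty$, because $\Phi\in L^{3/2}+L^3$ and $U(\tau)\to0$ in $L^3\cap L^{3/2}$. We fix $\tau_1$ with $F(\tau_1)\le F(0)/2$.

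For large $R$ let $\Theta=\log^3R$. Define $u_0=\Theta R^{-1}U_0(y/R)$ on the first end and $u_0=0$ elsewhere. The norms in the theorem are at most $C_k\Theta R^{2/p-1}$, so they tend to zero. Suppose that for a sequence $R\to\infty$ there are global solutions with $\|u\|_{C^2}\le\eta$. We derive a contradiction for small $\eta$. The constants below do not depend on $\eta$ and $R$.

{\em A priori bounds:} From $h(0)\le C\Theta R^{-2}$ and \eqref{basic} we obtain on $[0,\tau_1R^4]$
\begin{equation}\label{big}
h\le C\Theta R^{-2},\qquad\int_0^{\tau_1R^4}\|V\|^2\,dt\le C\Theta^2R^{-4},\qquad\|u\|+\int_0^{\tau_1R^4}\|V\|\,dt\le C\Theta .
\end{equation}
Summing \eqref{int1} gives $\|\nabla^2u\|\le C\eta$ for large $R$. Testing with $u$ and using \eqref{expH}, we find
\[
\|\nabla u\|^2=\int_M(|A|^2u^2-uLu)\,d\mu\le C\eta^2+C\|u\|h+C\eta\|\nabla u\|^2 .
\]
Thus $\|\nabla u\|\le C\eta$ for large $R$.

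{\em The rescaled limit:} On the $i$-th end consider the functions
\[
U_i^R(y,\tau)=\Theta^{-1}R\,u(Ry,R^4\tau),\qquad G_i^R(y,\tau)=\Theta^{-1}R^3H(Ry,R^4\tau).
\]
By \eqref{big} they are bounded in $L^\infty(L^2)$, and $\partial_\tau U_i^R$ is bounded in $L^2(L^2)$. By \eqref{int1}, $U_i^R$ is bounded in $L^\infty(W^{2,2}_{\rm loc}(\R^2\setminus\{0\}))$. For a subsequence we have $U_i^R\to U_i$ in $C^0(L^2_{\rm loc}(\R^2\setminus\{0\}))$, and $G_i^R\to G_i$ weakly.

Let $\xi\in C_c^\infty(\R^2\setminus\{0\})$ and $\xi_R=\xi(y/R)$. On the support of $\xi_R$ we have
\[
\|\nabla u\|\le C\Theta R^{-1},\qquad\int q(u)\,d\mu\le C\Theta^2R^{-2},\qquad\|(\cL-L)\xi_R\|\le C\|[u]\|\le C\Theta R^{-2}.
\]
As $\Theta/R\to0$, we can pass to the limit in \eqref{expq} and in $\frac{d}{dt}\int_M\xi_Rz\,d\mu=-\int H\cL\xi_R$. This gives $\Delta U_i=G_i$ and $\partial_\tau U_i+\Delta G_i=0$ on $\R^2\setminus\{0\}$.

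For almost every $\tau$, the defects of these two equations on $\R^2$ lie in $W^{-2,2}$ and are supported at the origin. So they are multiples of the Dirac measure, and in particular even. Hence the odd part of $U_i$ under $y\mapsto-y$ solves $\partial_\tau+\Delta^2=0$ on all of $\R^2$. By uniqueness it equals $U$ for $i=1$ and vanishes for $i\ne1$.

{\em No concentration at the origin:} Take $e=e_1$ in \eqref{law}. By \eqref{tail} we have $\phi=c_i\Phi+O(|y|^{-2})$ on the $i$-th end, with $c_1\ne0$. We claim that at time $\tau_1R^4$, for $0<\sigma<1$ and $r=\sigma R$,
\begin{equation}\label{noconc}
\limsup_{R\to\infty}\frac1\Theta\Big|\int_M\chi_r\phi z\,d\mu\Big|\le C\sigma^2+C\sum_i\|U_i(\tau_1)\|_{\{\sigma\le|y|\le2\sigma\}} .
\end{equation}
Let $\Psi$ be equal to $\frac12c_iy_1\log(|y|/r)$ on the $i$-th end, multiplied by a fixed cutoff function of that end. On $B_{2r}$ we have $L\Psi=\phi+O(\rho^{-2}\log R)$ and $|\Psi|\le C\rho\log R$. Further $\|\chi_r\Psi\|\le Cr^2$ and $\|[\Delta_M,\chi_r]\Psi\|\le C$. Integrating by parts, we get
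\[
\Big|\int_M\chi_r\phi z\,d\mu\Big|\le Cr^2h+C\|u\|_{\Omega_r}+C\log R\int_{B_{2r}}\rho\,|H-Lu|\,d\mu+C\log^2R .
\]
By \eqref{expH} and $\|\nabla u\|\le C$, the last integral is at most $C(1+\|\rho\nabla^2u\|_{B_{2r}})$. By \eqref{int1} this is at most $C(1+Rh+\|\rho^{-1}u\|_{B_{16R}})\le C\log R$. Since $\log^2R=o(\Theta)$, the claim \eqref{noconc} follows.

{\em Conclusion:} We integrate \eqref{law} with $r=R$ over $[0,\tau_1R^4]$ and divide by $\Theta$. By the a priori bounds, the second term on the right contributes at most $C\eta$, and the third at most $C\Theta/R$. The right hand side of \eqref{noconc} tends to zero with $\sigma$, so we can pass to the limit on the left. Only the odd parts of the $U_i$ contribute. With $\chi=\chi(|y|)$ we arrive at
\[
|c_1|\,\bigg|\Big[\int_{\R^2}\chi\Phi U\,dy\Big]_0^{\tau_1}+\int_0^{\tau_1}\!\!\int_{\R^2}\Delta U\,[\Delta,\chi]\Phi\,dy\,d\tau\bigg|\le C\eta .
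\]
Since $\Delta((1-\chi)\Phi)=-[\Delta,\chi]\Phi$, the double integral equals $\big[\int_{\R^2}(1-\chi)\Phi U\,dy\big]_0^{\tau_1}$. Therefore $|c_1|\,|F(\tau_1)-F(0)|\le C\eta$, which is false for small $\eta$.
\end{proof}

\end{document}
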